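\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\makeatletter
\@namedef{subjclassname@2020}{\textup{2020} Mathematics Subject Classification}
\makeatother

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Age}{Age}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dens}{dens}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Finite bases for solvable $A$-groups]
{Finite bases for solvable groups with abelian Sylow subgroups and their flat extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20E10, 08C15, 16Y60, 03C20}
\keywords{$A$-group, finite basis problem, quasivariety, well-quasi-ordering, flat semiring}

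\begin{abstract}
We prove that the finite solvable groups of bounded exponent with
abelian Sylow subgroups are well-quasi-ordered by embedding. It follows
that every variety of solvable $A$-groups has a finite basis of
identities, which settles the solvable case of a problem posed by
Olshanskii in 1973. Every quasivariety of such groups has a finite basis
of quasi-identities, and among solvable varieties of finite exponent
this hereditary property characterizes the Sylow condition. As
applications, the flat extension of a solvable $A$-group is a finitely
based semiring exactly when the group has finite exponent, and the
finite basis problem is solved for locally Clifford natural inverse
semirings with such subgroups.
\end{abstract}

\maketitle

\section{Introduction}

A locally finite group is an \emph{$A$-group} if its Sylow subgroups are
abelian. This condition decides several finite basis problems.
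Olshanskii \cite{Ol74} proved that the quasi-identities of a finite
group have a finite basis exactly when it is an $A$-group. Jackson
\cite{Jackson} carried this theorem over to flat extensions of groups,
which are additively idempotent semirings. The same condition enters the
classification by Shao and Yue \cite[Theorem 5.17]{SY} of the finitely
based finite naturally semilattice-ordered inverse semigroups.

Much less is known for infinite groups. Shao and Yue reduce the problem
for arbitrary flat group extensions and natural Clifford semirings to a
question on quasi-identities of groups of finite exponent
\cite[Theorem 4.6 and Corollary 5.8]{SY}. They show that the Sylow
condition is no longer necessary \cite[Proposition 6.10]{SY}, and its
sufficiency is left undecided. The corresponding question for identities
is Olshanskii's Problem 4.48 in the Kourovka Notebook \cite{Kourovka},
where it is still listed as open: is every variety of $A$-groups
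finitely based?

The answer is positive for a variety generated by a finite group, by
the theorem of Oates and Powell \cite{OP}, and for a metabelian variety,
by Cohen's theorem \cite{Cohen}. Already the variety
$\mathfrak A_p\mathfrak A_q\mathfrak A_r$, for three distinct primes, is
of neither kind; it occurs in the classification of solvable
just-non-Cross varieties \cite{Ol71}. Without the Sylow condition there
are continuum many solvable varieties of finite exponent \cite{Ol70},
and Gao and Zhou \cite{GZ} have recently constructed an explicit minimal
nonfinitely based variety of groups. The general positive results of
Krasil'nikov \cite{Kr} on groups with nilpotent derived subgroup and of
Zhou and Gao \cite{ZG} on groups of exponent four do not reach
$A$-groups of derived length three or more.

Our main result is that, in every infinite sequence of finite solvable
$A$-groups of bounded exponent, some term embeds in a later one
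(Theorem~\ref{thm:wqo}). Consequently all varieties and all
quasivarieties of solvable $A$-groups are finitely based, whatever the
derived length (Theorem~\ref{thm:fb}). This answers Problem 4.48 for
solvable varieties, and in particular for varieties of odd exponent.
The problem for varieties containing a nonabelian finite simple group is
not settled here. Within solvable varieties of finite exponent, the
Sylow condition is also necessary for the embedding theorem
(Corollary~\ref{cor:exact}). For solvable $A$-groups the reductions of
\cite{SY} thus become explicit criteria (Theorems~\ref{thm:flat}
and~\ref{thm:clifford}).

The proof builds a group from abelian layers and examines it through
random subgroups with a fixed number of generators. In an ultraproduct,
everything that such a subgroup detects is controlled by finitely many
characters of the layers. To pass from one layer to the next we prove
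the same for the linear relations of vectors in coprime modules, by
decomposing the vectors into weight components as in Clifford theory.
The use of measures and finitely satisfiable types in ultraproducts is
borrowed from model theory, as in \cite{Hr}, and our rank is modelled on
that of Morley \cite{Morley}. The idea that a large structure is
universal over a bounded set of parameters comes from the noetherianity
theorems for tensors in \cite{Draisma,BDR}.

Section~\ref{sec:prelim} introduces towers, markings and the measure.
Section~\ref{sec:main} proves the group-theoretic results.
Section~\ref{sec:flat} applies them to semirings.

\section{Preliminaries}\label{sec:prelim}

\subsection{$A$-groups and towers}

Let $\mathcal A_e$ be the class of solvable $A$-groups of exponent
dividing $e$. The derived length of a finite solvable $A$-group is at
most the number of primes dividing its order \cite{Taunt}. Hence the
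members of $\mathcal A_e$ have derived length at most the number $n(e)$
of primes dividing $e$.

\begin{lemma}\label{lem:Ae}
The class $\mathcal A_e$ is a locally finite, finitely based variety.
\end{lemma}

\begin{proof}
The groups of exponent dividing $e$ and derived length at most $n(e)$
form a locally finite variety defined by two identities. Its finite
$A$-groups are closed under subgroups, quotients and finite products, so
$\mathcal A_e$ is a subvariety. Membership in this subvariety depends
only on two-generated subgroups. The free group of rank two in
$\mathcal A_e$ is finite, hence finitely presented, and its relators
complete a finite basis.
\end{proof}

Write $\Z_q=\Z/q\Z$. Fix prime powers $q_1,\dots,q_l$. A \emph{tower} of
this \emph{type} and of \emph{length} $l$ is a finite group $G=G_l$
together with decompositions
\[
 G_0=1,\qquad G_j=V_j\rtimes G_{j-1}\quad(1\leq j\leq l),
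\]
where $V_j$ is a free $\Z_{q_j}$-module, possibly zero, on which
$G_{j-1}$ acts as a group of order prime to $q_j$. The character group
$\wh V_j=\Hom(V_j,\Z_{q_j})$ is a $G_{j-1}$-module under
$(h\lambda)(v)=\lambda(h^{-1}vh)$.

\begin{lemma}\label{lem:tower}
For each $e$, all finite members of $\mathcal A_e$ are towers of one
common type.
\end{lemma}

\begin{proof}
Let $D$ be the last nontrivial term of the derived series of
$G\in\mathcal A_e$, and let $V$ be its Sylow $p$-subgroup. If $D=G$,
then $V$ is a direct factor. Otherwise let $K$ be the preceding term and
$Q$ a Hall $p'$-subgroup of $K$. The subgroup $VQ=DQ$ is normal in $G$,
so $G=VN_G(Q)$ by the Frattini argument. The intersection
$V\cap N_G(Q)=C_V(Q)$ is centralized by $Q$ and by a Sylow $p$-subgroup
of $K$. It is therefore a $p$-subgroup of $Z(K)\cap K'$, and is trivial
by transfer.

Thus $G=V\rtimes H$. Since Sylow $p$-subgroups are abelian, $H$ acts on
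$V$ as a $p'$-group. By \cite[Theorem 5.2.2]{Gor}, $V$ is a direct sum
of $H$-invariant homocyclic groups of distinct exponents. Take these as
the last layers and continue with $H$. The resulting type lists the
prime power divisors of $e$, grouped by primes, $n(e)$ times.
\end{proof}

\subsection{Probes and markings}

For $r\geq1$ define finite groups
\[
 F_r^0=1,\qquad F_r^j=(\Z_{q_j}F_r^{j-1})^r\rtimes F_r^{j-1}.
\]
A \emph{probe} of \emph{rank} $r$ in a tower $G$ is an array
$\theta=(v_{j,s})$ with $v_{j,s}\in V_j$ for $1\leq j\leq l$ and
$0\leq s\leq r$. Let $\Omega_r(G)$ be the set of these probes. A probe
defines homomorphisms $\theta_j\colon F_r^j\to G_j$ recursively. For
$w=\bar wa$ with $\bar w\in F_r^{j-1}$ and
$a=(a_1,\dots,a_r)\in(\Z_{q_j}F_r^{j-1})^r$, put
\begin{equation}\label{eq:probe}
 \theta_j(w)=v_{j,0}^{-1}\,\theta_{j-1}(\bar w)\,u_j(a)\,v_{j,0},
 \qquad u_j(a)=\sum_{s=1}^r\theta_{j-1}(a_s)v_{j,s}\in V_j.
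\end{equation}
Thus $v_{j,1},\dots,v_{j,r}$ are generators and $v_{j,0}$ is a
conjugating element.

We define \emph{markings} $m$ of a tower together with their
\emph{traces} $\theta^*m$ and an order on the traces.
\begin{enumerate}[$(\rm a)$]
\item A \emph{coordinate} of level $j$ is a character
$\lambda\in\wh V_j$. Its trace is the function
\[
 (s,w)\longmapsto(\theta_{j-1}(w)\lambda)(v_{j,s})
 \qquad(0\leq s\leq r,\ w\in F_r^{j-1}).
\]
These traces are ordered by equality.
\item A \emph{vector} of level $j\geq0$ is an element $\tau\in T^d$,
given together with $T$. Here $T$ is a finite $kG_j$-module, $k$ is a
finite commutative ring of prime power characteristic, and $G_j$ acts on
$T$ as a group of order prime to that characteristic. For
$f\in(kF_r^j)^d$ put $f(\theta)\tau=\sum_i\theta_j(f_i)\tau_i$. The
trace is the module of \emph{relations}
\[
 R_\tau(\theta)=\{f:f(\theta)\tau=0\}.
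\]
These traces are ordered by reverse inclusion.
\item A \emph{tuple} of markings has the tuple of their traces as its
trace. The order is componentwise. The empty tuple is allowed.
\item A \emph{family} is a finite set of markings of one sort. Its trace
is the down-set generated by the traces of its members. The order is
inclusion.
\end{enumerate}
The \emph{sort} of a marking records how it is built, including the
levels, the rings $k$ and the lengths of tuples, but not the sizes of
modules or families. For each sort and rank, the traces lie in a finite
ordered set that does not depend on the tower.

The \emph{age} $\Age(m)$ is the down-set generated by the traces of $m$
of all ranks. A sort is \emph{finitely determined} if every down-set
$\mathcal K$ of traces of that sort admits an integer $r_0$ with the
following property: whenever the traces of rank at most $r_0$ of a
marked tower lie in $\mathcal K$, its whole age lies in $\mathcal K$.

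\subsection{Ultraproducts and measure}

Fix a nonprincipal ultrafilter on $\mathbb N$, and let $\M$ be the
ultrapower of the structure of hereditarily finite sets. Elements of
$\M$ are called \emph{internal}. A sequence of marked towers
$(G_x,m_x)$ of fixed type and sort gives an internal marked tower
$(G,m)$. ``Almost all $x$'' refers to the ultrafilter. Types, sorts and
ranks are always standard, and ``finite'' keeps its ordinary meaning.
By \L o\'s's theorem, for each rank the traces of $m$ are those of $m_x$
for almost all $x$.

We use \emph{saturation}: countably many definable sets with the finite
intersection property have a common element. A \emph{model} is a
countable elementary submodel $M$ of $\M$ containing the tower under
discussion. Every countable set lies in a model. Write
$M\langle\theta\rangle$ for the set of elements definable from $M$ and
$\theta$. As $\M$ has a definable linear order, every finite set
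definable over $M\langle\theta\rangle$ is contained in
$M\langle\theta\rangle$.

\begin{lemma}\label{lem:determined}
A sort is finitely determined if and only if, for every internal marking
$m$ of that sort, $\Age(m_x)\subseteq\Age(m)$ for almost all $x$. In
that case the defining property of $r_0$ also holds for internal
markings, and these have only countably many ages.
\end{lemma}

\begin{proof}
For the forward implication take $\mathcal K=\Age(m)$. If finite
determination fails for $\mathcal K$, choose $m_x$ with all traces of
rank at most $x$ in $\mathcal K$ and with
$\Age(m_x)\not\subseteq\mathcal K$. Then $\Age(m)\subseteq\mathcal K$,
which proves the converse. The property of $r_0$ transfers by
\L o\'s's theorem. It shows that an age is determined by its integer
$r_0$ and its members of rank at most $r_0$.
\end{proof}

The standard part of the density $\dens$ of internal subsets of
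$\Omega_r(G)$ extends to a probability measure $\Pr$, the Loeb measure
\cite{Loeb}. It satisfies Fubini's theorem \cite{Keisler}. ``Almost all
$\theta$'' refers to this measure, in every rank. A set is
\emph{$M$-measurable} if it belongs to the $\sigma$-algebra generated by
the subsets of $\Omega_r(G)$ lying in $M$. Conditional expectation with
respect to this $\sigma$-algebra is written $\mathbb E[\,\cdot\mid M]$.

\begin{lemma}[Finite satisfiability]\label{lem:coheir}
Let $M$ be a model and $a\in\M$. For almost all $\theta$, every
$M\langle\theta\rangle$-definable set containing $a$ meets $M$. In
particular, if $a\notin M$, then $a\notin M\langle\theta\rangle$ for
almost all $\theta$.
\end{lemma}

\begin{proof}
Fix one of the countably many formulas $\psi(\theta,y)$ over $M$, and
put $E_y=\{\theta:\psi(\theta,y)\}$. Suppose that
$E_a\setminus\bigcup_{y\in M}E_y$ has probability greater than a
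rational $\varepsilon>0$. Given $y_1,\dots,y_n\in M$, elementarity
supplies $y_{n+1}\in M$ such that
$E_{y_{n+1}}\setminus\bigcup_{i\leq n}E_{y_i}$ has density greater than
$\varepsilon$. This gives infinitely many disjoint sets of such density,
which is impossible.
\end{proof}

\section{Solvable $A$-groups}\label{sec:main}

The main results are the following.

\begin{theorem}\label{thm:wqo}
For every $e$, the finite solvable $A$-groups of exponent dividing $e$
are well-quasi-ordered by embedding. That is, in every infinite sequence
of such groups some term embeds in a later term.
\end{theorem}

\begin{theorem}\label{thm:fb}
Every variety of solvable $A$-groups has a finite basis of identities.
Every quasivariety of solvable $A$-groups has a finite basis of
quasi-identities.
\end{theorem}

\begin{proof}[Proof from Theorem~\ref{thm:wqo}]
Such a class $\mathcal Q$ is periodic and closed under direct products,
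so it lies in some $\mathcal A_e$. Among the finite groups of
$\mathcal A_e\setminus\mathcal Q$ there are finitely many such that
every other one contains a copy of one of them. For each of these choose
a quasi-identity of $\mathcal Q$ that fails in it, or an identity if
$\mathcal Q$ is a variety. A member of $\mathcal A_e$ satisfying the
chosen formulas has all its finitely generated subgroups in
$\mathcal Q$, and so belongs to $\mathcal Q$. Now apply
Lemma~\ref{lem:Ae}.
\end{proof}

\begin{corollary}\label{cor:exact}
For a solvable variety $\mathcal V$ of groups of finite exponent, the
following conditions are equivalent:
\begin{enumerate}[$(\rm i)$]
\item $\mathcal V$ consists of $A$-groups;
\item the finite members of $\mathcal V$ are well-quasi-ordered by
embedding;
\item every subquasivariety of $\mathcal V$ is finitely based.
\end{enumerate}
\end{corollary}

\begin{proof}
The two theorems show that (i) implies (ii) and (iii). If (i) fails,
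then $\mathcal V$ contains a nonabelian finite $p$-group $P$. Its
quasivariety is not finitely based \cite{Ol74}, so (iii) fails. The
variety generated by $P$ is locally finite and finitely based \cite{OP}.
The preceding proof, with this variety in place of $\mathcal A_e$, shows
that (ii) fails too.
\end{proof}

\subsection{Cores and bases}

Let $m$ be a marking of an internal tower, $c$ an internal tuple of
coordinates, and $M$ a model. Probes compared with each other always
have the same rank.

We call $c$ a \emph{core} of $m$ if, for almost all $\theta$, every
probe $\theta'$ with $\theta'^*c=\theta^*c$ satisfies
$\theta'^*m\leq\theta^*m$. Adding coordinates to a core gives a core. A
sort is \emph{good} if its internal markings $m$ have cores and the sort
of $(c,m)$ is finitely determined for every tuple $c$ of coordinates.

We call $c\in M$ a \emph{base} of $m$ over $M$ if the following holds.
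Whenever $B$ is $M$-measurable, $\Pr B>0$, and a probe $\theta'$
satisfies $\theta^*c=\theta'^*c$ for all $\theta\in B$, we have
\[
 \Pr\{\theta\in B:\theta^*m\geq\theta'^*m\}>0.
\]
The \emph{law} of $m$ over $M$ is the collection of conditional
probabilities $\Pr[\theta^*m=t\mid M]$, taken over all ranks and all
$t$.

For vectors of one sort write $\alpha\preceq\beta$ if
$R_\beta(\theta)\subseteq R_\alpha(\theta)$ for almost all $\theta$. If
$T\in M$ and $\tau\in T^d$, a \emph{best approximation} to $\tau$ in $M$
is a vector $\tau^0\in T^d\cap M$ such that
\[
 \tau-\tau^0\preceq\tau-\tau^1\qquad\text{for all }\tau^1\in T^d\cap M.
\]
We call $\nu$ \emph{free} over $M$ if $0$ is a best approximation to it.
In particular $\tau-\tau^0$ is free.

\begin{theorem}\label{thm:technical}
The following statements hold for internal towers of every type.
\begin{enumerate}[$(\rm A)$]
\item The sorts of coordinate tuples are finitely determined. Each trace
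of a coordinate tuple occurs with positive probability. Over each model,
every coordinate tuple has a base, and coordinate tuples have only
countably many laws.
\item Every sort is good.
\item If $M$ is a model containing $T$, every vector in $T^d$ has a best
approximation in $M$.
\end{enumerate}
\end{theorem}

We prove this by induction on the length. For length zero there are no
coordinates and the traces are constant, so (A) and (B) are immediate.
For (C), elementarity gives $\tau^0\in M$ satisfying $f\tau^0=f\tau$ for
each of the finitely many $f\in k^d$ with $f\tau\in M$.

The next lemma contains the formal part of the induction.

\begin{lemma}[Good sorts]\label{lem:good}
Assume {\rm(A)} for a given type.
\begin{enumerate}[$(\rm i)$]
\item Let $m$ have a good sort. For each $\theta'$, the event
$\theta^*m\geq\theta'^*m$ has positive probability. Over each model, $m$
has a base, and the markings of its sort have countably many laws.
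\item Let $a$ have a good sort and let $M$ be a model. There is an
$M$-definable set $U\ni a$ of markings with the following property. If
$B$ is $M$-measurable, $D$ is a down-set of traces, and $\theta^*a\in D$
for almost all $\theta\in B$, then for almost all $\theta\in B$ we have
$\theta^*b\in D$ simultaneously for all $b\in U$.
\item Coordinate tuples have good sorts. Tuples and families formed from
good sorts have good sorts.
\end{enumerate}
\end{lemma}

We call a set $U$ as in (ii) a \emph{neighbourhood} of $a$ over $M$.
There are only countably many $M$-definable sets, hence only countably
many neighbourhoods.

\begin{proof}
(i) Let $c$ be a core of $m$. The probes with $\theta^*c=\theta'^*c$
have positive probability, and almost all of them satisfy
$\theta^*m\geq\theta'^*m$. The latter fact also shows that a base of $c$
is a base of $m$. Almost surely, $\theta^*m$ is the largest $t$ with
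$(\theta^*c,t)\in\Age(c,m)$. Thus the law of $m$ is determined by this
age and the law of $c$, and both range over countable sets.

(ii) Let $c$ be a base of $a$ over $M$ and put
\[
 U=\{b:\Age(c,b)\subseteq\Age(c,a)\}.
\]
By Lemma~\ref{lem:determined} only finitely many ranks need be tested,
so $U$ is $M$-definable. We claim that
\begin{equation}\label{eq:nbhd}
 \Pr\{\theta\in B:\theta^*c=\theta'^*c\}>0
 \quad\Longrightarrow\quad \theta'^*b\in D\ \text{ for all }b\in U.
\end{equation}
Indeed, some $\theta''$ has $\theta''^*c=\theta'^*c$ and
$\theta''^*a\geq\theta'^*b$. As $c$ is a base, some $\theta\in B$ with
$\theta^*a\in D$ has $\theta^*a\geq\theta''^*a$. This proves
\eqref{eq:nbhd}, whose hypothesis holds for almost all $\theta'\in B$.

(iii) A coordinate tuple is its own core, and cores of the components
together form a core of a tuple. Let $m$ be a family, and choose a model
containing it. By saturation, finitely many of the neighbourhoods
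constructed in (ii) for members of $m$ cover $m$. Let $c$ consist of the
corresponding bases. Suppose that the event $B$ defined by
$\theta^*(c,m)=(c',D)$ has positive probability. By \eqref{eq:nbhd},
every $\theta'$ with $\theta'^*c=c'$ satisfies $\theta'^*m\subseteq D$.
Thus $c$ is a core.

It remains to verify the condition of Lemma~\ref{lem:determined} for
$(c,m)$, where $m$ is a tuple or a family. We may enlarge $c$ to a core
of $m$. For almost all $x$ we have $\Age(c_x)\subseteq\Age(c)$, and
$\Age(c_x,a_x)\subseteq\Age(c,a)$ for each component $a$ if $m$ is a
tuple. If $m$ is a family, finite determination applied to
$\mathcal K=\bigcup_{a\in m}\Age(c,a)$ shows that, for almost all $x$,
all $b\in m_x$ satisfy $\Age(c_x,b)\subseteq\mathcal K$. Given a probe
$\pi$ of such a $G_x$, the set of $\theta$ with $\theta^*c=\pi^*c_x$ has
positive probability. Choose $\theta$ in it for which $\theta^*m$ is the
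largest trace on that set. The inclusions above give
$\pi^*m_x\leq\theta^*m$.
\end{proof}

\subsection{Coordinates in the last layer}

Until the end of Section~\ref{sec:best}, let $l\geq1$ and assume
Theorem~\ref{thm:technical} for length $l-1$. Write
\[
 G=V\rtimes H,\qquad q=q_l,\qquad F=F_r^l,\qquad\bar F=F_r^{l-1},
\]
and let $p$ be the prime dividing $q$. A probe is
$\theta=(\eta,v_0,\dots,v_r)$ with $\eta\in\Omega_r(H)$. We use $\theta$
and $\eta$ also for the homomorphisms $F\to G$ and $\bar F\to H$.
Markings of $H$ are markings of $G$ whose traces depend only on $\eta$.

A tuple $\lambda\in\wh V^d$ of coordinates is also a vector of $H$ over
$\Z_q$; in that role it is written $[\lambda]$. Its trace as a
coordinate tuple amounts to the $r+1$ linear functionals
\[
 f\longmapsto(f(\eta)\lambda)(v_s)\qquad\text{on }(\Z_q\bar F)^d.
\]
They vanish on $R_\lambda(\eta)$. Every character of a subgroup of
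$\wh V$ is evaluation at an element of $V$. Hence, for fixed $\eta$, the
trace is uniformly distributed on all $(r+1)$-tuples of functionals
vanishing on $R_\lambda(\eta)$. Let $p_\lambda(t,\eta)$ be the
proportion of $(v_0,\dots,v_r)$ giving the trace $t$. It depends only on
$t$ and $R_\lambda(\eta)$.

\begin{lemma}[Independence]\label{lem:free}
Let $\nu\in\wh V^d$ be free over $M$.
\begin{enumerate}[$(\rm i)$]
\item For almost all $\theta$, if $f(\eta)\nu\in M\langle\theta\rangle$,
then $f(\eta)\nu=0$.
\item Let $E\subseteq\Omega_r(G)$ belong to $M$, with fibres
$E_\eta\subseteq V^{r+1}$. For almost all $\eta$ and every $t$, the part
of $E_\eta$ on which $\nu$ has trace $t$ has density infinitely close to
$\dens(E_\eta)\,p_\nu(t,\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:coheir}, almost surely $f(\eta)\nu=f(\eta)\nu^1$
for some $\nu^1\in\wh V^d\cap M$. Thus
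$f\in R_{\nu-\nu^1}(\eta)\subseteq R_\nu(\eta)$.

(ii) For fixed $\eta$, the trace is a homomorphism from $V^{r+1}$ onto a
finite group. The characters of that group pull back to the characters
$(f_0(\eta)\nu,\dots,f_r(\eta)\nu)$ of $V^{r+1}$. By Parseval's
identity, at most $n^2$ Fourier coefficients of $E_\eta$ have modulus at
least $1/n$. So a character with a noninfinitesimal coefficient belongs
to $M\langle\eta\rangle$. By (i), the coefficients at the nonzero
pulled-back characters are infinitesimal. Fourier inversion on the
finite group gives the assertion.
\end{proof}

Integrating (ii) and approximating by members of $M$, we obtain
\begin{equation}\label{eq:independence}
 \Pr\{\theta\in B:\eta\in X,\ \theta^*\nu=t\}
 =\int_X\Pr[B\mid\eta]\,p_\nu(t,\eta)\,d\eta
\end{equation}
for $M$-measurable $B$ and measurable $X\subseteq\Omega_r(H)$. The
function $\Pr[B\mid\eta]$ is $M$-measurable.

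\begin{proposition}\label{prop:A}
Statement {\rm(A)} holds for length $l$. Every sort of markings of $H$
is good as a sort of markings of $G$.
\end{proposition}

\begin{proof}
Let $\lambda\in\wh V^d$ and let $m$ be a marking of $H$. By induction,
for almost all $x$ and every probe $\pi$ of $G_x$ there is $\eta$ with
$R_\lambda(\eta)\subseteq R_{\lambda_x}(\pi)$ and
$\eta^*m\geq\pi^*m_x$. We can then choose $v_0,\dots,v_r$ so that
$\theta^*\lambda=\pi^*\lambda_x$. Hence the sort of $(\lambda,m)$ is
finitely determined. A core in $H$ remains a core in $G$, so the second
assertion follows.

Now let $m$ be a coordinate tuple of $H$, and fix a probe $\theta'$ over
$\eta'$. By Lemma~\ref{lem:good}(i) for $H$, with positive probability
$R_\lambda(\eta)\subseteq R_\lambda(\eta')$ and $\eta^*m=\eta'^*m$. For
these $\eta$ we have $p_\lambda(\theta'^*\lambda,\eta)>0$. Thus the
trace $\theta'^*(\lambda,m)$ occurs with positive probability.

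Given a model $M$, use (C) for $H$ to write $\lambda=\lambda_0+\nu$ with
$\lambda_0\in M$ and $\nu$ free. Let $c$ be a base of $([\nu],m)$ in
$H$. We show that $(c,\lambda_0)$ is a base of $(\lambda,m)$. Let $B$
and $\theta'$ be as in the definition of a base. The $M$-measurable set
of $\eta$ with $\Pr[B\mid\eta]>0$ has positive probability. It therefore
has a subset $X$ of positive probability on which
$R_\nu(\eta)\subseteq R_\nu(\eta')$ and $\eta^*m=\eta'^*m$. By
\eqref{eq:independence}, with positive probability $\theta\in B$,
$\eta\in X$ and $\theta^*\nu=\theta'^*\nu$. Traces of coordinates are
additive, so these $\theta$ satisfy
$\theta^*(\lambda,m)=\theta'^*(\lambda,m)$.

Finally, \eqref{eq:independence} shows that the law of $(\lambda,m)$ is
determined by $\lambda_0\in M$ and the law of $([\nu],m)$. There are
countably many possibilities for each.
\end{proof}

\subsection{Separation of weights}

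Let $\tau\in T^d$ be a vector of level $l$ over $k$. If the
characteristic of $k$ is a power of $p$, then $V$ acts trivially and the
relations are pulled back from $k\bar F$. In this case goodness and (C)
follow from Proposition~\ref{prop:A} and the induction hypothesis.

Assume from now on that $p$ is invertible in $k$. Extend scalars to
$k'=k[X]/(\Phi_q(X))$, where $\Phi_q$ is the cyclotomic polynomial. This
ring is free over $k$, so the relation modules of $\tau$ over $k$ and
over $k'$ determine each other in an order-preserving way. A $k$-linear
retraction $k'\to k$ turns a best approximation over $k'$ into one over
$k$. We may therefore suppose that $k$ contains a root $\zeta$ of
$\Phi_q$. Then
\[
 T=\bigoplus_{\mu\in\wh V}T_\mu,\qquad
 T_\mu=\{t:vt=\zeta^{\mu(v)}t\text{ for all }v\in V\},\qquad
 hT_\mu=T_{h\mu}.
\]
Write $\tau_\mu$ for the component of \emph{weight} $\mu$, and
$\tau_A=\sum_{\mu\in A}\tau_\mu$ for an internal set $A\subseteq\wh V$.
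The \emph{support} of $\tau$ is $\{\mu:\tau_\mu\neq0\}$. For
$w=\bar wa\in F$ put $h_w=\eta(\bar w)$. By \eqref{eq:probe},
\begin{equation}\label{eq:action}
 \theta(w)t=\zeta^{\mu(v_0)-(h_w\mu)(v_0)+\mu(u_l(a))}\,h_wt
 \qquad(t\in T_\mu).
\end{equation}
The exponent is a linear function of the trace of $\mu$, with
coefficients depending only on $w$.

For a finite subgroup $\Delta\leq\wh V$ and $\lambda\in\wh V$, consider
the marking
\[
 a(\lambda)=\bigl((\lambda+\delta)_{\delta\in\Delta},\
 (\tau_{i,\lambda+\delta})_{i\leq d,\,\delta\in\Delta}\bigr).
\]
It consists of coordinates and one vector of $H$, so its sort is good.
By \eqref{eq:action}, for each $f\in(kF)^d$ there is a down-set $D_f$,
depending only on $f$ and the sort, such that
\begin{equation}\label{eq:piece}
 f(\theta)\tau_{\lambda+\Delta}=0
 \quad\Longleftrightarrow\quad\theta^*a(\lambda)\in D_f.
\end{equation}
We shall show that, for a suitable $\Delta$, these pieces determine the
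relations of $\tau$. The proof is an induction on a rank of the support.

Put $\omega=e^{2\pi i/q}$. For $\lambda\in\wh V$ let $\phi_\lambda$ be
the collection of functions
\[
 \phi_\lambda^f(\theta)=\omega^{(f(\eta)\lambda)(v_0)}
 \qquad(r\geq1,\ f\in\Z_q\bar F).
\]
It is a point in a product of unit balls of the spaces
$L^2(\Omega_r(G))$, which is compact in the product of the weak
topologies. For internal $\Lambda\subseteq\wh V$, let
$\mathcal L(\Lambda)$ be the closure of
$\{\phi_\lambda:\lambda\in\Lambda\}$, and put
$\mathcal L=\mathcal L(\wh V)$. Multiplication by $\phi_\delta$ is a
homeomorphism of $\mathcal L$ carrying $\mathcal L(\Lambda)$ onto
$\mathcal L(\Lambda+\delta)$. Write
$\phi_{\lambda/M}=\mathbb E[\phi_\lambda\mid M]$.

\begin{lemma}[Rank]\label{lem:rank}
Let $M$ be a model and $\Lambda\subseteq\wh V$ an internal set.
\begin{enumerate}[$(\rm i)$]
\item If $\phi\in\mathcal L(\Lambda)$, then
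$\mathbb E[\phi\mid M]=\phi_{\lambda/M}$ for some $\lambda\in\Lambda$.
\item If every $M$-definable set containing $\lambda$ meets
$\Lambda\cap M$, then $\phi_{\lambda/M}\in\mathcal L(\Lambda)$.
\item The space $\mathcal L$ has no nonempty perfect subset.
\end{enumerate}
\end{lemma}

\begin{proof}
For a set $E\in M$ of probes, closeness of $\int_E\phi_\lambda^f$ to a
given number can be expressed by $M$-definable conditions on $\lambda$.
There are countably many such integrals, so saturation gives (i). In
(ii) we obtain $\lambda_n\in\Lambda\cap M$ whose integrals converge to
those of $\lambda$. The $\phi_{\lambda_n}$ are bounded and
$M$-measurable, so they converge weakly to $\phi_{\lambda/M}$.

Inside a nonempty perfect set one can construct a binary tree of
nonempty closed sets, separating the two successors of each node by an
integral over an internal set. Let $M$ contain these countably many
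sets. The branches give continuum many values of
$\mathbb E[\phi\mid M]$. By (i) they give continuum many laws of
coordinates over $M$, contrary to Proposition~\ref{prop:A}.
\end{proof}

Thus every point of $\mathcal L$ has an ordinal Cantor--Bendixson rank,
and multiplication by $\phi_\delta$ preserves it. By compactness, for
nonempty $\Lambda$ the rank attains a maximum on $\mathcal L(\Lambda)$,
at finitely many points. We call these the \emph{top points}.

\begin{proposition}[Separation of weights]\label{prop:separation}
There is a finite subgroup $\Delta\leq\wh V$ such that, for almost all
$\theta$,
\[
 R_\tau(\theta)=\bigcap_{\lambda\in\wh V}R_{\tau_{\lambda+\Delta}}(\theta).
\]
The same is then true for every larger finite subgroup.
\end{proposition}

\begin{proof}
The right side is contained in the left side for all $\theta$ and
$\Delta$, and it grows with $\Delta$. We prove the opposite inclusion by
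induction on the maximal rank in $\mathcal L(\Lambda)$, where $\Lambda$
is the support of $\tau$. The case $\tau=0$ is trivial.

Let $\psi_1,\dots,\psi_n$ be the top points of $\mathcal L(\Lambda)$.
Choose a model $M$ containing $T$ and $\tau$ over which they are all
measurable. Call $\lambda\in\Lambda$ a \emph{top weight} if
$\phi_{\lambda/M}$ is a top point. Fix such a weight, put
$\phi=\phi_{\lambda/M}$, and write $\lambda=\lambda_0+\nu$ with
$\lambda_0\in M$ and $\nu$ free over $M$.

\emph{Step 1: a relation splits according to the action on $\nu$.}
For $f\in(kF)^d$ and $\kappa\in\wh V$, the $\kappa$-component of
$f(\theta)\tau$ is $\sum_{w\in F}t_w$, where
\[
 t_w=\theta(w)\sum_if_i(w)\,\tau_{i,h_w^{-1}\kappa}
\]
and $f_i(w)$ is the coefficient of $w$ in $f_i$. We claim that, for
almost all $\theta$ with $f(\theta)\tau=0$ and every $\kappa=h\lambda$
with $h\in\eta(\bar F)$,
\begin{equation}\label{eq:split}
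 \sum_{w:\,h_w\nu=h\nu}t_w=0.
\end{equation}
Partition the set of probes with $f(\theta)\tau=0$ by the trace of
$\lambda_0$, and let $E\in M$ be one part. For almost all
$\theta\in E$, the fibre $E_\eta$ has noninfinitesimal density. By
Lemma~\ref{lem:free}(ii), it realizes every trace of $\nu$ that occurs
over $\eta$. Given $v\in V$, choose $\theta'\in E$ over $\eta$ whose
$\nu$-trace is the one obtained from $\theta$ by replacing $v_0$ with
$v_0+v$. The trace of $\lambda_0$ is unchanged. By \eqref{eq:action},
passing from $\theta$ to $\theta'$ multiplies $t_w$ by
$\zeta^{(h_w^{-1}h\nu-h\nu)(v)}$. Therefore
\[
 \sum_w\zeta^{(h_w^{-1}h\nu)(v)}t_w=0\qquad\text{for all }v\in V.
\]
Orthogonality of characters gives \eqref{eq:split}.

\emph{Step 2: the elements fixing $\nu$ fix the stabilizer of $\phi$.}
Put $L=\{\epsilon\in\wh V:\phi\,\phi_\epsilon=\phi\}$. For
$f\in\Z_q\bar F$ let $P_f(\eta)=\Pr[f(\eta)\nu=0\mid M]$. Equation
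\eqref{eq:independence} gives
\[
 \phi^f(\theta)=\phi^f_{\lambda_0}(\theta)\,P_f(\eta).
\]
If $\epsilon\in L$, it follows that $(f(\eta)\epsilon)(v_0)=0$ for
almost all $\theta$ with $P_f(\eta)>0$. A nonzero character vanishes on
at most half of $V$, so $f(\eta)\epsilon=0$ for almost all $\eta$ in the
$M$-measurable set where $P_f>0$. Countably many neighbourhoods of
vectors $[\epsilon]$ cover $L$. By Lemma~\ref{lem:good}(ii), one
exceptional null set therefore serves for all $\epsilon\in L$. Moreover,
$f(\eta)\nu=0$ almost surely implies $P_f(\eta)>0$. Taking $f=w-1$ for
$w\in\bar F$, we conclude that for almost all $\theta$,
\begin{equation}\label{eq:fix}
 h\in\eta(\bar F),\quad h\nu=\nu\quad\Longrightarrow\quad
 h\epsilon=\epsilon\ \text{ for all }\epsilon\in L.
\end{equation}

\emph{Step 3: only finitely many displacements of $\lambda$ matter.}
Discard the null sets of probes at which \eqref{eq:fix},
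Lemma~\ref{lem:free}(i), or Lemma~\ref{lem:coheir} for $\lambda$ fails.
Call $\delta$ \emph{admissible} if
$\phi\,\phi_\delta\in\mathcal L(\Lambda)$ and $\delta=h\lambda-\lambda$,
where $h\in\eta(\bar F)$ for a remaining probe of some rank and
$h\nu=\nu$. Then $\phi\,\phi_\delta$ has the same rank as $\phi$, so it
is one of the $\psi_i$.

Suppose that admissible $\delta,\delta'$, with witnesses $h,h'$, give
the same $\psi_i$. Then $\epsilon=\delta-\delta'$ lies in $L$, and both
$h$ and $h'$ fix it by \eqref{eq:fix}. For $g=h'^{-1}h$ we obtain
$g\lambda=\lambda+\epsilon$ and $g\epsilon=\epsilon$. Since $g$ acts on
the $p$-group $\wh V$ with order prime to $p$, this forces $\epsilon=0$.
There are thus at most $n$ admissible elements.

Let $\Delta(\phi)$ be the set of $\delta\in\wh V\cap M$ such that
$\phi\,\phi_\delta\in\mathcal L(\Lambda)$ and the event
$\eta(w)\lambda=\lambda+\delta$ has positive probability for some $r$
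and some $w\in\bar F$. This probability equals
$\int\phi^{w-1}\overline{\phi^1_\delta}$, so $\Delta(\phi)$ depends only
on $\phi$ and not on $\lambda$. Its elements are admissible by
Lemma~\ref{lem:free}(i). Hence it is finite.

We claim that, for almost all $\theta$ and all $h\in\eta(\bar F)$,
\begin{equation}\label{eq:displacement}
 h\nu=\nu,\quad h\lambda\in\Lambda\quad\Longrightarrow\quad
 h\lambda-\lambda\in\Delta(\phi).
\end{equation}
Indeed, $\delta=h\lambda-\lambda=h\lambda_0-\lambda_0$ lies in
$M\langle\theta\rangle$, and $\lambda\in\Lambda-\delta$.
Lemmas~\ref{lem:coheir} and~\ref{lem:rank}(ii) give
$\phi\in\mathcal L(\Lambda-\delta)$, so $\delta$ is admissible. As there
are finitely many admissible elements, almost surely $\delta$ is a value
that arises in this way with positive probability. Such a value lies in
$M$ by Lemma~\ref{lem:coheir}, and hence in $\Delta(\phi)$.

\emph{Step 4: the pieces at the top weights inherit all relations.}
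By Lemma~\ref{lem:rank}(i), each $\psi_i$ comes from a top weight. Let
$\Delta\subseteq M$ be the finite subgroup generated by
$\Delta(\psi_1),\dots,\Delta(\psi_n)$. Every
$\mu\in(\lambda+\Delta)\cap\Lambda$ is a top weight. Indeed,
$\phi_{\mu/M}=\phi\,\phi_{\mu-\lambda}$ has the rank of $\phi$ and lies
in $\mathcal L(\Lambda)$ by Lemma~\ref{lem:rank}(ii). Steps 1--3 apply
to $\mu$, with the same free part $\nu$.

Suppose $f(\theta)\tau=0$. A nonzero component of
$f(\theta)\tau_{\lambda+\Delta}$ would have weight $\kappa=h\mu$ for
such a $\mu$ and some $h\in\eta(\bar F)$. This component is the sum of
the $t_w$ with $h_w^{-1}h\mu\in\mu+\Delta$. If $t_w\neq0$, then
$h_w^{-1}h\mu\in\Lambda$. For these $w$, by \eqref{eq:displacement} and
Lemma~\ref{lem:free}(i), almost surely
\[
 h_w^{-1}h\mu\in\mu+\Delta\quad\Longleftrightarrow\quad h_w\nu=h\nu.
\]
So the component vanishes by \eqref{eq:split}. We have proved
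$\tau_{\lambda+\Delta}\preceq\tau$ for every top weight $\lambda$.

\emph{Step 5: removal of the top weights.}
The sets $\{\theta:f(\theta)\tau=0\}$ belong to $M$. Apply
Lemma~\ref{lem:good}(ii) to $a(\lambda)$ and use \eqref{eq:piece}. Each
top weight then lies in an $M$-definable set $U\subseteq\wh V$ such
that, for almost all $\theta$, the relations of $\tau$ kill all
$\tau_{\mu+\Delta}$ with $\mu\in U$. The top weights form a countable
intersection of $M$-definable sets. By saturation, finitely many of the
sets $U$ cover them. Let $A$ be the union of the corresponding sets
$U+\Delta$.

For almost all $\theta$, the relations of $\tau$ kill every piece
$\tau_{\mu+\Delta}$ with $\mu\in A$. They therefore kill $\tau_A$ and
$\tau'=\tau-\tau_A$. The support of $\tau'$ is $\Lambda\setminus A$. By
Lemma~\ref{lem:rank}(i), $\mathcal L(\Lambda\setminus A)$ contains none
of the $\psi_i$. Induction gives a finite subgroup $\Delta'$ for
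$\tau'$. On a coset of $\Delta+\Delta'$, the component of $\tau$ is a
sum of $\Delta$-pieces of $\tau_A$ and $\Delta'$-pieces of $\tau'$. Thus
$\Delta+\Delta'$ has the required property.
\end{proof}

\begin{proposition}\label{prop:B}
Statement {\rm(B)} holds for length $l$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:A} and Lemma~\ref{lem:good}(iii), only vectors
$\tau$ of level $l$ remain. Take $\Delta$ from
Proposition~\ref{prop:separation}. The family
$m=\{a(\lambda):\lambda\in\wh V\}$ has a good sort. Put
\[
 R^m(\theta)=\{f:\theta^*m\subseteq D_f\}.
\]
This module decreases as $\theta^*m$ increases. By \eqref{eq:piece},
$R^m(\theta)\subseteq R_\tau(\theta)$ for all $\theta$, with equality
for almost all $\theta$. Hence a core of $m$ is a core of $\tau$.

Let $c$ be a coordinate tuple. For almost all $x$ we have
$\Age(c_x,m_x)\subseteq\Age(c,m)$, and
$R^{m_x}(\pi)\subseteq R_{\tau_x}(\pi)$ for all probes $\pi$ of $G_x$.
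Given $\pi$, Lemma~\ref{lem:good}(i) shows that
$\theta^*(c,m)\geq\pi^*(c_x,m_x)$ with positive probability. Choose such
a $\theta$ with $R_\tau(\theta)=R^m(\theta)$. Then
$R_\tau(\theta)\subseteq R_{\tau_x}(\pi)$. So
$\Age(c_x,\tau_x)\subseteq\Age(c,\tau)$, and
Lemma~\ref{lem:determined} applies.
\end{proof}

\subsection{Best approximations}\label{sec:best}

Vectors of level $l$ now have neighbourhoods. This has two consequences.

\begin{lemma}\label{lem:dcc}
\begin{enumerate}[$(\rm i)$]
\item There is no infinite strictly descending chain in
$(T^d,\preceq)$.
\item Let $T\in M$ and $\tau\in T^d$. There is an internal subgroup
$Z_\tau\in M$ of $T^d$ which consists of vectors $\alpha\preceq\tau$ and
contains all such vectors lying in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\tau^1\succeq\tau^2\succeq\cdots$, and take a model $M$
containing $T$ and these vectors. By saturation there is $\alpha$ such
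that every $M$-definable set containing $\alpha$ contains $\tau^m$ for
infinitely many $m$. We have $\alpha\preceq\tau^n$ for all $n$.
Otherwise the set of probes with
$R_{\tau^n}(\theta)\not\subseteq R_\alpha(\theta)$ would have density
above some rational $\varepsilon>0$, and the same would hold with some
$\tau^m$, $m>n$, in place of $\alpha$. Every member of a neighbourhood
of $\alpha$ is consequently below all $\tau^n$. Some $\tau^m$ is such a
member, so the chain stabilizes.

(ii) Put $Y=\{\alpha\in T^d\cap M:\alpha\preceq\tau\}$. Let $B_f$ be the
set of $\theta$ for which $f(\theta)$ kills $Y$. It is a countable
intersection of members of $M$, and it contains almost all $\theta$ with
$f(\theta)\tau=0$. Let $\bar Y$ be the set of $\alpha\in T^d$ such that
every $M$-definable set containing $\alpha$ meets $Y$.

If $\alpha\in\bar Y$, then $f(\theta)\alpha=0$ for almost all
$\theta\in B_f$. Suppose instead that this fails with probability
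greater than a rational $\varepsilon>0$. Choose $E\in M$ containing
$B_f$ with $\Pr(E\setminus B_f)<\varepsilon$. Then some $\alpha'\in Y$
has $f(\theta)\alpha'\neq0$ on a subset of $E$ of density greater than
$\varepsilon$. This subset lies in $E\setminus B_f$, a contradiction.

The set $\bar Y$ contains $Y$ and is a countable intersection of
$M$-definable sets. By saturation, it is covered by finitely many
neighbourhoods of its members. Let $Z_\tau$ be the internal subgroup
generated by their intersections with $T^d$. For almost all
$\theta\in B_f$, the map $f(\theta)$ kills these generators and hence
kills $Z_\tau$.
\end{proof}

\begin{proposition}\label{prop:C}
Statement {\rm(C)} holds for length $l$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:dcc}(i), we may replace $\tau$ by a $\preceq$-minimal
member of $\tau+(T^d\cap M)$. Let $\tau^1\in T^d\cap M$ and put
$\sigma=\tau-\tau^1$. We must show $\tau\preceq\sigma$. It suffices to
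prove
\begin{equation}\label{eq:sum}
 \tau^1\in Z_\tau+Z_\sigma.
\end{equation}
Indeed, elementarity then gives $\tau^1=\alpha+\beta$ with
$\alpha\in Z_\tau\cap M$ and $\beta\in Z_\sigma\cap M$. The vector
$\tau-\alpha=\sigma+\beta$ is below both $\tau$ and $\sigma$, and
minimality gives $\tau\preceq\tau-\alpha\preceq\sigma$.

Choose $\Delta$ as in Proposition~\ref{prop:separation} for both $\tau$
and $\sigma$, and put $\Delta_0=\Delta\cap M$. Let
$A=\lambda+\Delta_0$ with $\lambda\in\wh V\cap M$. The weights of
$f(\theta)\tau_A$ lie in $M\langle\theta\rangle$. By
Lemma~\ref{lem:coheir}, those of
$f(\theta)\tau_{(\lambda+\Delta)\setminus A}$ almost surely do not.
Hence $\tau_A\preceq\tau_{\lambda+\Delta}\preceq\tau$, and likewise
$\sigma_A\preceq\sigma$.

Regard $(\tau_{i,\mu})_{i\leq d,\,\mu\in A}$ as a vector of $H$, and let
$(y_{i,\mu})$ be a best approximation to it in $M$. Define
$\alpha\in T^d\cap M$ by letting $\alpha_i$ be the sum, over $\mu\in A$,
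of the $\mu$-components of the $y_{i,\mu}$. We claim that
\begin{equation}\label{eq:local}
 \tau_A-\alpha\preceq(\tau-\tau')_A\qquad\text{for all }\tau'\in T^d\cap M.
\end{equation}
Suppose $f(\theta)(\tau-\tau')_A=0$. By \eqref{eq:action}, the
$\kappa$-component of this equation has the form
\[
 \sum_{i,\mu,w}c_{i,\mu,w}\,\eta(w)(\tau_{i,\mu}-\tau'_{i,\mu})=0,
\]
where $w\in\bar F$ and only terms with $\eta(w)\mu=\kappa$ occur. By the
choice of $y$, this relation almost surely remains true with $y_{i,\mu}$
in place of $\tau'_{i,\mu}$. Taking $\kappa$-components once more shows
that the $\kappa$-component of $f(\theta)(\tau_A-\alpha)$ is zero. This
proves \eqref{eq:local}.

For $\tau'=0$, \eqref{eq:local} gives $\alpha\preceq\tau_A\preceq\tau$.
For $\tau'=\tau^1$ it gives
\[
 \tau^1_A-\alpha=(\tau_A-\alpha)-\sigma_A\preceq\sigma_A\preceq\sigma.
\]
Thus $\tau^1_A\in Z_\tau+Z_\sigma$ for every coset $A$ of $\Delta_0$
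lying in $M$. By elementarity the same holds for every coset. Summing
over the cosets in the internal group $Z_\tau+Z_\sigma$ proves
\eqref{eq:sum}.
\end{proof}

Propositions~\ref{prop:A}, \ref{prop:B} and~\ref{prop:C} complete the
induction and prove Theorem~\ref{thm:technical}.

\subsection{Embeddings}

\begin{proof}[Proof of Theorem~\ref{thm:wqo}]
By Lemma~\ref{lem:tower}, the groups in a given sequence are towers of
one type. Mark each of them by the tuple of families
$(\wh V_1,\dots,\wh V_l)$ consisting of all coordinates. By
Theorem~\ref{thm:technical}(B) and Lemma~\ref{lem:determined}, the age
of some term $G'$ is contained in the age of the ultraproduct.

Choose a probe $\pi=(v'_{j,s})$ of $G'$ such that $v'_{j,0}=0$ and
$v'_{j,1},\dots,v'_{j,r}$ generate $V'_j$ for every $j$. By
\L o\'s's theorem, some later term $G$ has a probe $\theta$ whose trace
dominates that of $\pi$. Thus every $\lambda'\in\wh{V'_j}$ has the same
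trace as some $\lambda\in\wh V_j$. In the notation of \eqref{eq:probe},
this gives $\lambda'(u'_j(a))=\lambda(u_j(a))$ for all $a$. Hence
$u_j(a)=0$ implies $u'_j(a)=0$. Let $U_j\leq V_j$ be the image of $u_j$.
We obtain an $F_r^{j-1}$-equivariant surjection
\[
 U_j\longrightarrow V'_j,\qquad u_j(a)\longmapsto u'_j(a).
\]

Put $K_j=\theta_j(F_r^j)$. We show by induction that $\pi_j$ factors
through a split surjection $K_j\to G'_j$. Conjugation by $v_{j,0}$
identifies $K_j$ with $U_j\rtimes K_{j-1}$. The maps $U_j\to V'_j$ and
$K_{j-1}\to G'_{j-1}$ therefore combine to give the required surjection.
Through a section $G'_{j-1}\to K_{j-1}$, the map $U_j\to V'_j$ becomes a
homomorphism of $G'_{j-1}$-modules. It has an additive section, because
$V'_j$ is free over $\Z_{q_j}$. The group $G'_{j-1}$ acts on $U_j$ as a
group of order prime to $q_j$, so averaging gives an equivariant
section. Together the two sections split $K_j\to G'_j$. For $j=l$ we
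obtain an embedding of $G'$ in $K_l\leq G$.
\end{proof}

\section{Flat group extensions and Clifford semirings}\label{sec:flat}

The \emph{flat extension} $\flat(G)$ of a group $G$ is the semiring
$G\cup\{0\}$ in which $0$ absorbs multiplication, $x+x=x$, and $x+y=0$
for $x\neq y$. We work in the signature $\{+,\cdot\}$ and write
$\mathsf V(S)$ for the variety generated by $S$.

Let $G$ have finite exponent. The subquasivarieties of the quasivariety
generated by $G$ correspond bijectively, through flat extension, to the
nontrivial subvarieties of $\mathsf V(\flat(G))$. A subquasivariety is
finitely based exactly when the corresponding variety is; see
\cite{Jackson} and \cite[Theorem 2.1]{RJZL}. If $G$ has no finite
exponent, then $\flat(G)$ is nonfinitely based \cite[Theorem 4.6]{SY}.

\begin{theorem}\label{thm:flat}
Let $G$ be a solvable group of any cardinality. All subvarieties of
$\mathsf V(\flat(G))$ are finitely based if and only if $G$ is an
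$A$-group of finite exponent. In particular, the flat extension of a
solvable $A$-group is finitely based if and only if the group has finite
exponent.
\end{theorem}

\begin{proof}
The case of unbounded exponent is covered by the result just quoted.
Suppose that $G$ has finite exponent $e$; it is then locally finite. If
$G$ is an $A$-group, its quasivariety lies in $\mathcal A_e$, and every
subquasivariety is finitely based by Theorem~\ref{thm:fb}. Otherwise $G$
contains a nonabelian finite $p$-group, whose quasivariety is not
finitely based \cite{Ol74}. The correspondence gives both conclusions.
\end{proof}

A \emph{natural inverse semiring} is an inverse semigroup whose natural
order has binary meets, with meet as addition. It is \emph{Clifford} if
it is a union of groups, and \emph{locally Clifford} if $fSf$ is
Clifford for every idempotent $f$.

\begin{theorem}\label{thm:clifford}
Let $S$ be a locally Clifford natural inverse semiring with zero, of any
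cardinality, whose maximal subgroups are solvable $A$-groups. Then $S$
is finitely based if and only if one of the following holds:
\begin{enumerate}[$(\rm i)$]
\item all subgroups of $S$ are trivial;
\item $S$ is Clifford and its subgroups have a common finite exponent.
\end{enumerate}
\end{theorem}

\begin{proof}
If $S$ is not Clifford, it is finitely based exactly when (i) holds
\cite[Corollary 5.10]{SY}. The case $S=\{0\}$ is trivial. Let
$S\neq\{0\}$ be Clifford, and let $G$ be the direct product of its
maximal subgroups. By \cite[Corollary 5.8]{SY}, $S$ is finitely based
exactly when $G$ has finite exponent and a finite basis of
quasi-identities. If the subgroups have a common exponent $e$, then
$G\in\mathcal A_e$ by Lemma~\ref{lem:Ae}, and the second requirement
follows from Theorem~\ref{thm:fb}.
\end{proof}

\end{document}
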